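\documentclass[12pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\RS}{\widehat{\mathbb{C}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\CV}{\mathcal{CV}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

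\title{Finiteness theorems for (anti)holomorphic correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the finiteness theorems of Ahlfors, Bers, and Sullivan to all (anti)holomorphic correspondences on the Riemann sphere. If $F$ has $b$ critical values and $r$ rational components, then, apart from elementary cases, the quotient of its regular set, punctured along the critical orbits, has hyperbolic area at most $2\pi(b+2r-2)$. The bound is attained both by Kleinian groups and by rational maps, and it excludes wandering components. We also prove that the Poincar\'e series of $F$ converges at only countably many points of the limit set, so that every non-atomic conformal measure is conservative for the grand orbit relation. As special cases, the group in any algebraic mating is a lattice whose coarea is bounded in terms of the bidegree, and the atoms of any conformal measure of any rational map lie in finitely many grand orbits.
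\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $\Gamma$ be a compact, possibly disconnected, Riemann surface. Let $\pi_1,\pi_2\colon\Gamma\to\RS$ be maps such that, on each component, both are non-constant, $\pi_1$ is holomorphic, and $\pi_2$ is holomorphic or antiholomorphic. The multivalued map $F=\pi_2\circ\pi_1^{-1}$ is an \emph{(anti)holomorphic correspondence}. A polynomial relation
\begin{equation*}
P(z,w)=0\qquad\text{or}\qquad P(\overline z,w)=0
\end{equation*}
in which every irreducible factor involves both variables defines such a correspondence, with $\Gamma$ the normalization of its curve. The graph of a rational map is one example. The union of the graphs of finitely many M\"obius transformations is another.

Fatou \cite{Fa} suggested that correspondences should provide a common theory of rational maps and Kleinian groups. The strongest evidence comes from \emph{matings}, which behave as a map on one part of the sphere and as a group on the rest. They were discovered by Bullett and Penrose \cite{BP94}, and large families are now known, see \cite{BL,LMM,BLLM,LLM}, the survey \cite{LM}, and the recent papers \cite{BLR,LMjM}. Hemmingsson, Li, and Li \cite{HLL} brought conformal measures into the subject. For correspondences that act on a minimal forward limit set as the inverse of a map, and are relatively hyperbolic there, they show that atoms can only lie on parabolic orbits, and they give conditions under which non-atomic conformal measures exist.

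These results concern correspondences of special forms. The two classical theories, on the other hand, rest on theorems that hold for every finitely generated Kleinian group or every rational map. For groups, these are the finiteness theorem of Ahlfors \cite{Ah} (completed in \cite{Be,Gr}), the area inequality of Bers \cite{Be}, and Sullivan's finiteness of cusps \cite{Su81a}. For maps, there is Sullivan's theorem that there are no wandering domains \cite{Su85}. In both settings, Sullivan also proved that no set of positive area in the limit set or Julia set meets each grand orbit at most once \cite{Su81b,Su85}. Our aim is to prove theorems of this kind for arbitrary correspondences. We begin with the sets involved.

\begin{definition}
The \emph{grand orbit} $\cO(z)$ is the class of $z$ under the equivalence relation generated by $\pi_1(p)\sim\pi_2(p)$, $p\in\Gamma$. A set is \emph{invariant} if it is a union of grand orbits, and an open set is \emph{wandering} if it meets each grand orbit in a finite set. The \emph{regular set} $\Omega$ of $F$ is the union of all wandering open sets, and the \emph{limit set} is $\Lambda\coloneqq\RS\smallsetminus\Omega$.
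\end{definition}

A closely related notion of regular set is studied in \cite{BP01}. Unlike the forward limit sets of \cite{HLL}, the set $\Lambda$ takes both $F$ and $F^{-1}$ into account. All hyperbolic metrics below have curvature $-1$, groups of isometries of $\bD$ may reverse orientation, and a \emph{lattice} is a discrete such group of finite coarea.

We first state what our results give in two familiar settings. The first is that of matings, where we make no assumption on the dynamics outside the part on which the group acts.

\begin{thmx}\label{thm:mating}
Let $F$ be defined by a polynomial of bidegree $(d_z,d_w)$. Suppose that some component $U$ of $\Omega$ admits a conformal map onto $\bD$ that takes the grand orbits in $U$ to the orbits of a discrete group $H$ of isometries of $\bD$. Then $H$ is a lattice and
\begin{equation*}
\area(\bD/H)\leq4\pi(2d_zd_w-d_z-d_w).
\end{equation*}
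\end{thmx}

For the second, we need conformal measures. A \emph{branch} is a map that is locally a finite composition of germs $\pi_2\circ\pi_1^{-1}$ and $\pi_1\circ\pi_2^{-1}$, taken at points of $\Gamma$ where neither projection is ramified. We write $|Df|$ for the norm of the derivative in the spherical metric.

\begin{definition}
Let $\delta>0$. A finite Borel measure $\nu$ on $\Lambda$ is \emph{$\delta$-conformal}, or simply \emph{conformal}, if
\begin{equation}\label{eq:conf}
\nu(f(A))=\int_A|Df|^\delta\,\mathrm d\nu
\end{equation}
for each injective branch $f$ and each Borel subset $A$ of its domain. It is \emph{conservative} if every Borel set that meets each grand orbit at most once has measure zero.
\end{definition}

\begin{thmx}\label{thm:rational}
Let $\nu$ be a conformal measure on the Julia set of a rational map of degree at least two. Then the atoms of $\nu$ lie in finitely many grand orbits, and the non-atomic part of $\nu$ is conservative.
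\end{thmx}

Conservativity here refers to grand orbits. It should not be confused with recurrence of the map, which can fail \cite{AL}.

Both theorems follow from general statements, for which we need some more notation. Let $\CV$ be the finite set of critical values of $\pi_1$ and $\pi_2$, and let $r$ be the number of components of $\Gamma$ of genus zero. For a finite set $B\supseteq\CV$, put $\Omega_B\coloneqq\Omega\smallsetminus\cO(B)$, and let $\Omega_B/F$ be the space of grand orbits in $\Omega_B$. The following is the main result of the paper.

\begin{thmx}\label{thm:area}
Let $F$ be an (anti)holomorphic correspondence, and let $B\supseteq\CV$ be a finite set such that $\Omega_B$ is nonempty and omits at least three points. Then $\Omega_B/F$ is a hyperbolic orbifold, and
\begin{equation}\label{eq:area}
\area(\Omega_B/F)\leq2\pi\bigl(|B|+2r-2\bigr).
\end{equation}
In particular, $\Omega_B/F$ has at most $84(|B|+2r-2)$ components, each the quotient of $\bD$ by a lattice. Moreover, no component of $\Omega_B$ is wandering unless $\RS\smallsetminus\Omega_B$ is finite.
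\end{thmx}

\begin{rem}
One can always enlarge $B$ to contain three points, so the theorem applies to every correspondence with $\Omega\neq\emptyset$.
\end{rem}

Our last result concerns the limit set. For $z\notin\cO(\CV)$ and $s>0$, we define the Poincar\'e series
\begin{equation*}
P_s(z)\coloneqq\sum_{w\in\cO(z)}\sup\bigl\{|Df(z)|^s: f\text{ is a branch with }f(z)=w\bigr\}.
\end{equation*}
If it converges, then every branch fixing $z$ has $|Df(z)|=1$, so each supremum is over a single value. We call $z$ \emph{elliptic} if it is fixed by a holomorphic branch whose multiplier has modulus $1$ but is different from $1$. The statement below also mentions \emph{indiscrete domains}. These play the role of rotation domains and superattracting basins, and are introduced in Definition~\ref{def:indiscrete}.

\begin{thmx}\label{thm:series}
Let $F$ be an (anti)holomorphic correspondence.
\begin{enumerate}
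\item\label{it:D1} For each $s>0$, the set $\mathcal D_s\coloneqq\{z\in\Lambda\smallsetminus\cO(\CV):P_s(z)<+\infty\}$ is countable. Every non-atomic conformal measure is conservative.
\item\label{it:D2} Suppose that $F$ has only finitely many indiscrete domains up to equivalence. Then the non-elliptic points of $\mathcal D_s$ lie in finitely many grand orbits, and so do the non-elliptic atoms of any conformal measure.
\end{enumerate}
\end{thmx}

The assumption in (\ref{it:D2}) holds for Kleinian groups, for rational maps, and whenever $\Lambda$ has empty interior. We do not know whether it always holds, nor whether $\mathcal D_s$ can contain infinitely many elliptic orbits.

To our knowledge, no finiteness theorem has been available for general correspondences. The closest earlier work is that of McMullen and Sullivan \cite{MS}, who describe the Teichm\"uller space of a general family of covering relations; our description of the quotient and our division into discrete and indiscrete domains follow theirs. Deformations alone cannot give Theorem~\ref{thm:area}, since they do not detect rigid components such as the modular orbifold. Ye \cite{Ye} recently gave a new proof of Sullivan's theorem by comparing hyperbolic areas, and Lim \cite{Li} applied the method to Lebesgue measure on Julia sets. That method uses finite sets that are forward invariant under a map, which a correspondence need not have.

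We follow instead the method of Bers \cite{Be}, who counted automorphic forms of high weight by solving a $\dbar$-equation. He recorded the failure of a solution to be invariant as a class in Eichler cohomology, which requires the branches to be M\"obius. The observation behind this paper is that the failure can be recorded as a section of a line bundle on $\Gamma$. Two further ingredients are needed. Lemma~\ref{le:isometric} replaces the density of repelling fixed points, which is not available for correspondences, and Proposition~\ref{prop:decay} controls the solution near an arbitrary limit set. For Theorem~\ref{thm:series}, we apply the construction to point masses along an orbit. Series of this kind were used by Sullivan \cite{Su81a} for cusps, and by Levin \cite{Le} and Makienko \cite{Ma} for summable critical orbits. The new difficulty is that $\Lambda$ may have positive area or even interior; it is dealt with in Lemmas~\ref{le:limitpart} and~\ref{le:ratio}.

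We close the introduction with an outline. Section~\ref{sec:defs} contains the remaining definitions and the basic properties of the regular set. In Section~\ref{sec:examples}, we discuss examples, show that \eqref{eq:area} is sharp, and deduce Theorems~\ref{thm:mating} and~\ref{thm:rational} from the general theorems. In Section~\ref{sec:potentials}, we construct invariant solutions of the $\dbar$-equation. We use them to prove Theorem~\ref{thm:area} in Section~\ref{sec:area} and Theorem~\ref{thm:series} in Section~\ref{sec:series}.

\section{Branches, indiscrete domains, and the quotient of the regular set}\label{sec:defs}

In this section, we collect the properties of $\Omega$ that the proofs require. The letter $C$ denotes a constant whose value may change from line to line.

The maps $\pi_1$ and $\pi_2$ are open and finite-to-one, so $\Omega$ is invariant. For a finite set $B\supseteq\CV$, the set $\cO(B)$ is locally finite in $\Omega$. Hence $\Omega_B$ is open and invariant.

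If $z\notin\cO(\CV)$, then every point of $\cO(z)$ is the image of $z$ under a branch. If $W$ is an open invariant set disjoint from $\cO(\CV)$, then $\pi_1^{-1}(W)=\pi_2^{-1}(W)$, and both projections are finite coverings of $W$. Thus a branch defined near a point of $W$ can be continued along every path in $W$.

The germs of branches are parametrized by open subsets of countably many fiber products of copies of $\Gamma$. They are therefore the germs of a countable family of injective branches. In particular, only countably many points are fixed by a holomorphic germ of a branch other than the identity, and there are only countably many elliptic points.

\begin{definition}\label{def:indiscrete}
An open invariant set $W$ disjoint from $\cO(\CV)$ is \emph{isometric} if it carries a continuous conformal metric that is preserved by all branches. We denote by $\cI$ the union of the sets $W\smallsetminus\Omega$ over all isometric $W$. The components of $\cI$ are the \emph{indiscrete domains} of $F$. Two components of $\cI$, or of $\Omega_B$, are \emph{equivalent} if some grand orbit meets both.
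\end{definition}

\begin{lemma}\label{le:isometric}
Let $W$ be isometric and $z\in W\smallsetminus\Omega$. Then there is a disk around $z$ on which a sequence of holomorphic branches, all different from the identity, converges uniformly to the identity. This disk is disjoint from $\Omega$. In particular, $W\cap\partial\Omega=\emptyset$, and $\cI$ is open.
\end{lemma}

\begin{proof}
Let $D$ be a disk centered at $z$ with $\overline D\subseteq W$. Every germ of a branch at a point of $D$ extends to a branch $D\to W$, which is a local isometry of the invariant metric. Let $D_n\subseteq D$ be disks shrinking to $z$. No $D_n$ is wandering, so we can choose pairwise distinct branches $f_n$ on $D$ with $f_n(D_n)\cap D_n\neq\emptyset$.

Since the $f_n$ preserve the lengths of paths, $f_n(z)\to z$, and for large $n$ they map a fixed smaller disk into $D$. By Montel's theorem, we may assume that they all have the same orientation and converge near $z$ to a map $f$. Continuity of the metric gives $|Df(z)|=1$. The branches $f_{n+1}^{-1}\circ f_n$, for large $n$, then have the required properties on a small disk around $z$.

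These branches have countably many fixed points in total. Every other point $y$ of the disk is an accumulation point of $\cO(y)$, so $y\notin\Omega$. As $\Omega$ is open, it misses the disk.
\end{proof}

For the rest of this section, suppose that $\Omega_B$ is nonempty and omits at least three points. Let $\rho$ be the density of the hyperbolic metric of $\Omega_B$ with respect to the spherical metric. Coverings are local isometries, so all branches preserve the hyperbolic metric.

Let $U$ be a component of $\Omega_B$ and $p_U\colon\bD\to U$ a universal covering. We denote by $G_U$ the set of isometries $\gamma$ of $\bD$ such that $p_U\circ\gamma=f\circ p_U$ near some point, for some branch $f$. By continuation, the same then holds near every point. Hence $G_U$ is a group containing the deck group of $p_U$, and its orbits are the preimages of the grand orbits.

The group $G_U$ is discrete. Indeed, suppose that $\gamma_n\to\id$ with $\gamma_n\neq\id$, and choose $\zeta\in\bD$ fixed by no $\gamma_n$. Then the grand orbit of $p_U(\zeta)\in\Omega$ accumulates at $p_U(\zeta)$, which is impossible. We conclude that
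\begin{equation}\label{eq:quotient}
\Omega_B/F=\bigsqcup_U\bD/G_U,
\end{equation}
where $U$ runs over one component from each equivalence class. This is the orbifold structure in Theorem~\ref{thm:area}.

\begin{lemma}\label{le:isolated}
Every isolated point of $\RS\smallsetminus\Omega_B$ belongs to $\cO(B)$.
\end{lemma}

\begin{proof}
Suppose that $a\notin\cO(B)$ is such a point. Then every point of $\cO(a)$ is a puncture of $\Omega_B$. Around each of them, take the horodisk of boundary length $1$, with the puncture filled in. These disks are embedded and pairwise disjoint. Each has a coordinate $t$, unique up to rotation, in which the hyperbolic metric is $|\mathrm dt|/(|t|\log(1/|t|))$.

The disks contain no critical values. Each component of the preimage of one of them under $\pi_1$ or $\pi_2$ is therefore mapped isometrically, and is the filled horodisk of boundary length $1$ at a puncture of $\pi_1^{-1}(\Omega_B)$. It follows that the union of the disks is invariant, and that the metric $|\mathrm dt|$ makes it isometric. By Lemma~\ref{le:isometric}, $a\notin\partial\Omega$. Since $a\in\overline\Omega$, we get $a\in\Omega_B$, a contradiction.
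\end{proof}

For $z\in\Omega_B$, let $\tau(z)$ be the spherical distance from $z$ to $\partial\Omega_B$.

\begin{lemma}\label{le:metric}
There is a constant $C_0\geq10$ such that, with $\ell\coloneqq\log(C_0/\tau)$,
\begin{equation}\label{eq:metric}
\frac1{\tau\ell}\leq\rho\leq\frac C\tau\qquad\text{on }\Omega_B.
\end{equation}
Moreover, if $p\colon\bH\to U$ is a universal covering of a component of $\Omega_B$ by the upper half-plane, then
\begin{equation}\label{eq:cusp}
\ell(p(x+iy))\leq Cy\qquad\text{for }0\leq x\leq1\text{ and }y\geq1.
\end{equation}
\end{lemma}

\begin{proof}
The upper bound follows by comparison with an inscribed disk. For the lower bound, fix three points outside $\Omega_B$. Given $z$, let $a$ be a nearest point of $\partial\Omega_B$. Two of the three points are at a definite distance from $a$. Thus a M\"obius transformation from a fixed compact family sends $a$ and these two points to $0$, $1$, and $\infty$. Near $0$, the hyperbolic density of $\bC\smallsetminus\{0,1\}$ is $1/\bigl(|t|(\log(1/|t|)+O(1))\bigr)$. Hence
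\begin{equation*}
\rho\geq\frac{1-C\tau}{\tau(\log(1/\tau)+C)}
\end{equation*}
when $\tau$ is small. Since $\tau\log(1/\tau)$ is bounded and $\rho$ is bounded away from zero, the lower bound in \eqref{eq:metric} holds once $C_0$ is large.

That bound shows that $\log\ell$ is $1$-Lipschitz in the hyperbolic metric. The hyperbolic distance from $i$ to $x+iy$ is at most $1+\log y$, and \eqref{eq:cusp} follows.
\end{proof}

\section{Kleinian groups, rational maps, and matings}\label{sec:examples}

In this section, we assume Theorems~\ref{thm:area} and~\ref{thm:series}. We explain how they contain the classical theorems, and we prove Theorems~\ref{thm:mating} and~\ref{thm:rational}.

\subsection{Kleinian groups}
Let $\Gamma$ be the disjoint union of the graphs of $N$ generators of a non-elementary Kleinian group. Then $\CV=\emptyset$, $r=N$, and $\Omega$ is the domain of discontinuity. With $B=\emptyset$, the right-hand side of \eqref{eq:area} is $4\pi(N-1)$. This is the inequality of Bers, and Schottky groups attain it.

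The branches are the elements of the group, so there are no indiscrete domains by Lemma~\ref{le:isometric}. Suppose that the group is torsion-free. A parabolic fixed point $z$ is then non-elliptic. The translates of a small horoball at $z$ are disjoint and have diameters comparable to $|Df(z)|$, so $P_3(z)<+\infty$. Thus Theorem~\ref{thm:series} gives the finiteness of the number of cusps.

\subsection{Rational maps}
Let $\Gamma$ be the graph of a rational map $R$ of degree $d\geq2$, so that $r=1$ and $|\CV|\leq2d-2$. Repelling periodic points belong to $\Lambda$, hence so does the Julia set.

If $R$ had a wandering domain in the usual sense, then by a standard reduction \cite[Appendix~F]{Mi}, all iterates would be injective on one of its forward images. That image would be a component of $\Omega$ meeting each grand orbit at most once, which contradicts the last assertion of Theorem~\ref{thm:area}.

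Suppose that $R$ has $2d-2$ simple critical points whose forward orbits are infinite, pairwise disjoint, and attracted by attracting cycles. Then $\Omega_{\CV}/F$ is a union of tori with $2d-2$ punctures in total, and equality holds in \eqref{eq:area}.

\begin{proof}[Proof of Theorem~\ref{thm:rational}]
An isometric set contains no repelling or attracting periodic point. In particular, it lies in the Fatou set. Fatou and Koenigs coordinates show that $\Omega$ contains the parabolic basins, as well as the attracting basins of nonzero multiplier with the grand orbits of their cycles removed. Now take the superattracting basins and the grand orbits of the rotation domains, and remove $\overline{\cO(\CV)}$. The resulting set is disjoint from $\Omega$ and is isometric for its hyperbolic metric. It therefore equals $\cI$.

The set $\overline{\cO(\CV)}$ cuts each periodic rotation domain, and a fundamental annulus of each superattracting cycle, along finitely many circles (see \cite[Section~6]{MS}). Hence there are finitely many indiscrete domains up to equivalence.

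Every germ of a branch has the form $R^{-n}\circ R^m$, and if it has a fixed point and $m=n$, then it is the identity. An elliptic point is thus eventually mapped to an indifferent cycle, and there are finitely many such cycles. The non-atomic part of $\nu$ is again conformal, so both assertions follow from Theorem~\ref{thm:series}.
\end{proof}

\subsection{Matings}
We now bound the right-hand side of \eqref{eq:area} in terms of the bidegree.

\begin{proof}[Proof of Theorem~\ref{thm:mating}]
Take $B=\CV$. Then $U\smallsetminus\cO(B)$ is a component of $\Omega_B$ with infinite boundary, and its hyperbolic metric dominates that of $U$. Theorem~\ref{thm:area} gives $\area(\bD/H)\leq2\pi(|\CV|+2r-2)$.

We may assume that the polynomial has no repeated factors. Let its irreducible factors have bidegrees $(m_i,n_i)$, $1\leq i\leq c$. The corresponding component of $\Gamma$ has genus $g_i\leq(m_i-1)(n_i-1)$. By the Riemann--Hurwitz formula, $\pi_1$ and $\pi_2$ together have at most
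\begin{equation*}
4g_i-4+2m_i+2n_i\leq4m_in_i-2m_i-2n_i
\end{equation*}
ramification points on it. Since $\sum_im_in_i\leq d_zd_w-c(c-1)$ and $r\leq c$, we obtain $|\CV|+2r-2\leq2(2d_zd_w-d_z-d_w)$.
\end{proof}

\begin{ex}
The Bullett--Penrose correspondence $F_a$ is the composition of the relation $Z^2+ZW+W^2=3$ with a M\"obius involution $J_a$, see \cite{BP94}. Here $r=1$ and $\CV=\{\pm2,\,J_a(\pm2)\}$. Hence $\area(\Omega_{\CV}/F_a)\leq8\pi$ for every parameter $a$, whether or not $F_a$ is a mating.
\end{ex}

\section{Constructing invariant potentials}\label{sec:potentials}

In this section, we show that the equation $\dbar v=\mu$, with $\mu$ invariant, has an invariant solution once finitely many linear conditions are met. We then count the conditions. From now on, all vector spaces and dimensions are real.

Let $k\geq1$ be an integer. A \emph{$k$-field} is a tensor $v(z)\,\mathrm dz^{-k}$, and a \emph{$k$-form} is a tensor $\mu(z)\,\mathrm d\overline z\,\mathrm dz^{-k}$. We write $|v|$ and $|\mu|$ for their spherical norms. The pullback of a tensor by an antiholomorphic map is defined to be the complex conjugate of the usual pullback. With this convention, pullback is real-linear, preserves the type of a tensor, and commutes with $\dbar$. A tensor is \emph{invariant} if its pullbacks by $\pi_1$ and $\pi_2$ agree away from the ramification points, or equivalently, if it is preserved by all branches.

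A \emph{potential} of a $k$-form $\mu$ is a $k$-field $v$ with $\dbar v=\mu$ in the sense of distributions. The bundle of $k$-fields on $\RS$ has degree $2k$, so its first cohomology vanishes. Hence every $k$-form whose coefficient is a finite measure has a potential. It is unique up to adding a holomorphic $k$-field, and these form a space of dimension $4k+2$.

Locally, a potential is the Cauchy transform of $\mu$ plus a holomorphic function. Therefore $v\in L^p$ for every $p<2$, and $|v|$ is at most a constant divided by the distance to the support of $\mu$. If $\mu\in L^p$ with $2<p<+\infty$, then $v$ belongs to $W^{1,p}$ and is continuous.

We measure the failure of $v$ to be invariant by the following $k$-field on $\Gamma$:
\begin{equation*}
\nabla_Fv\coloneqq\pi_1^*v-\pi_2^*v.
\end{equation*}
If $\mu$ is invariant, then $\nabla_Fv$ is holomorphic away from the ramification points, by Weyl's lemma.

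\begin{prop}\label{prop:codim}
In any vector space of potentials of invariant $k$-forms whose coefficients are finite measures, the invariant potentials form a subspace of finite codimension.
\end{prop}

\begin{proof}
Suppose that $\pi_i$ has local degree $e$ at a point with local coordinate $\zeta$. Since $v$ is integrable, a change of variables shows that $\zeta^{(k+2)(e-1)}\pi_i^*v$ is integrable near that point. An integrable holomorphic function on a punctured disk has at most a simple pole. Thus $\nabla_Fv$ is meromorphic, with poles only at the ramification points and of order bounded in terms of $F$ and $k$. Such $k$-fields on $\Gamma$ form a finite-dimensional space.
\end{proof}

To obtain the constant in \eqref{eq:area}, we need an exact count. Until the end of Section~\ref{sec:area}, we assume that $B$ is as in Theorem~\ref{thm:area}. We call a measurable $k$-form $\mu$ \emph{admissible} if it is invariant, vanishes outside $\Omega_B$, and satisfies $|\mu|\leq C\rho^{1-k}$ on $\Omega_B$. Such a form is bounded, so its potentials are continuous. Near a point $a\in\RS$, we use a coordinate $t$ obtained by rotating $a$ to $0$.

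\begin{lemma}\label{le:taylor}
Let $v$ be a potential of an admissible $k$-form $\mu$. For each $a\notin\Omega_B$, there is a unique polynomial $Q_a$ of degree less than $k$ such that
\begin{equation*}
|v(t)-Q_a(t)|\leq C\bigl(|t|\log(1/|t|)\bigr)^k\qquad\text{for }|t|\leq1/4.
\end{equation*}
The constant $C$ does not depend on $a$, and $Q_a$ depends linearly on $v$.
\end{lemma}

\begin{proof}
The function $x\log(C_0/x)$ is increasing on $(0,\pi]$. So \eqref{eq:metric} shows that $g(t)\coloneqq\mu(t)/t^{k-1}$ satisfies $|g(t)|\leq C\log^{k-1}(1/|t|)$ on $\{|t|<1/2\}$, uniformly in $a$. Let $u$ be the Cauchy transform of the restriction of $g$ to this disk. It is uniformly bounded. Splitting the integral at $|\xi|=2|t|$, we find that
\begin{equation*}
|u(t)-u(0)|\leq\frac{|t|}\pi\int_{|\xi|<1/2}\frac{|g(\xi)|}{|\xi|\,|\xi-t|}\,\mathrm dA(\xi)\leq C|t|\log^k(1/|t|)
\end{equation*}
for $|t|\leq1/4$. The function $h\coloneqq v-t^{k-1}u$ is holomorphic and uniformly bounded on $\{|t|<1/2\}$. We take $Q_a$ to be the sum of $u(0)t^{k-1}$ and the Taylor polynomial of $h$ of degree $k-1$. Uniqueness is clear, and it implies linearity.
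\end{proof}

We say that a $k$-field is \emph{flat} at a point if it is $O\bigl((|t|\log(1/|t|))^k\bigr)$ in a local coordinate $t$ centered there. In Lemma~\ref{le:taylor}, flatness at $a$ means that $Q_a=0$. If $\pi_i$ has local degree $e$ at $p$, then pulling back turns the order of vanishing $k$ into $ek-(e-1)k=k$. Consequently,
\begin{equation}\label{eq:flat}
v\text{ is flat at }\pi_i(p)\quad\text{if and only if}\quad\pi_i^*v\text{ is flat at }p.
\end{equation}

For a finite-dimensional space $M$ of admissible $k$-forms, let $I(M)$ be the space of invariant potentials of forms in $M$ that are flat at each point of $B$.

\begin{prop}\label{prop:count}
Let $r_1$ be the number of components of $\Gamma$ of genus one. Then
\begin{equation*}
\dim I(M)\geq\dim M-2k\bigl(|B|+2r-2\bigr)-2(r+r_1-1).
\end{equation*}
\end{prop}

\begin{proof}
The potentials of forms in $M$ make up a space of dimension $\dim M+4k+2$. By Lemma~\ref{le:taylor}, flatness on $B$ imposes at most $2k|B|$ conditions. When they hold, $\pi_1^*v$ and $\pi_2^*v$ are bounded, by \eqref{eq:flat} and because $B\supseteq\CV$. Hence $\nabla_Fv$ is a holomorphic $k$-field on $\Gamma$.

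The space of such fields has dimension $4k+2$ on a sphere, $2$ on a torus, and $0$ in higher genus. So the equation $\nabla_Fv=0$ imposes at most $(4k+2)r+2r_1$ further conditions.
\end{proof}

The next proposition shows that invariance spreads flatness from the finite set $B$ to the whole boundary of $\Omega_B$.

\begin{prop}\label{prop:decay}
Every $v\in I(M)$ is flat at each point of $\partial\Omega_B$, and $|v|\leq C(\tau\ell)^k$ on $\Omega_B$.
\end{prop}

\begin{proof}
By \eqref{eq:flat} and invariance, $v$ is flat at each point of $\cO(B)$. The open set $W\coloneqq\{v\neq0\}$ is therefore invariant and disjoint from $\cO(B)$. The metric $|v(z)|^{-1/k}|\mathrm dz|$ makes it isometric. Since $\partial\Omega_B\subseteq\partial\Omega\cup\cO(B)$, Lemma~\ref{le:isometric} shows that $v=0$ on $\partial\Omega_B$.

Let $a\in\partial\Omega_B$. If $a$ is isolated in $\partial\Omega_B$, then a punctured disk around $a$ lies in $\Omega_B$. In this case $a\in\cO(B)$ by Lemma~\ref{le:isolated}, so $Q_a=0$. Otherwise, $v$ vanishes at nonzero points $t_n\to0$. Then $Q_a(t_n)=o(|t_n|^{k-1})$, and again $Q_a=0$. The estimate now follows by applying Lemma~\ref{le:taylor} at a nearest boundary point, since its constant is uniform and $v$ is bounded.
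\end{proof}

\section{The area of the quotient}\label{sec:area}

In this section, we prove Theorem~\ref{thm:area}. We first take $k=1$ to show that each component of the quotient has finite area, and then let $k\to+\infty$.

For a discrete group $G$ of isometries of $\bD$, let $\mathcal B_q(G)$ be the space of $G$-invariant holomorphic differentials $\phi(\zeta)\,\mathrm d\zeta^q$ on $\bD$ whose hyperbolic norm is bounded. We use two classical facts, see \cite{Ah,Kr}.

\begin{theorem}\label{thm:classical}
If $\mathcal B_2(G)$ is finite-dimensional, then $G$ is a lattice. If $G$ is a lattice, then
\begin{equation*}
\dim\mathcal B_q(G)=\frac q\pi\area(\bD/G)+O(1)\qquad\text{as }q\to+\infty.
\end{equation*}
\end{theorem}

These are usually stated for groups that preserve orientation. If the orientation-preserving subgroup $G^+$ has index two, then $\mathcal B_q(G^+)=\mathcal B_q(G)\oplus i\mathcal B_q(G)$ and the coarea doubles, so the general case follows.

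Let $U$ be a component of $\Omega_B$. A differential $\phi\in\mathcal B_{k+1}(G_U)$ descends to $U$. By the definition of $G_U$, it extends uniquely to an invariant differential on the components equivalent to $U$. We extend it by zero to the rest of the sphere. Then
\begin{equation*}
\mu_\phi\coloneqq\rho^{-2k}\,\overline\phi,
\end{equation*}
where $\rho^2$ is regarded as a tensor of type $\mathrm dz\,\mathrm d\overline z$, is an admissible $k$-form.

\begin{prop}\label{prop:lattice}
For each component $U$ of $\Omega_B$, the group $G_U$ is a lattice.
\end{prop}

\begin{proof}
Take $k=1$, and let $M$ be a finite-dimensional space of forms $\mu_\phi$ with $\phi\in\mathcal B_2(G_U)$. Suppose that $v\in I(M)$ is a potential of $\mu_\phi$. We claim that $\phi=0$.

We use the mollifier of Ahlfors \cite{Ah}. The functions
\begin{equation*}
\chi_n\coloneqq\min\bigl\{1,\,\max\{0,\,2-n^{-1}\log\ell\}\bigr\}
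\end{equation*}
have compact support in $U$, converge to $1$, and have gradient at most $1/(n\tau\ell)$. Let $\psi$ be an integrable holomorphic quadratic differential on $U$. By Proposition~\ref{prop:decay},
\begin{equation*}
\Bigl|\int_U\chi_n\mu_\phi\psi\Bigr|=\Bigl|\int_Uv\,\psi\,\dbar\chi_n\Bigr|\leq\frac Cn\int_U|\psi|.
\end{equation*}
Hence $\int_U\mu_\phi\psi=0$. Taking for $\psi$ the pushforward of $\zeta^j\,\mathrm d\zeta^2$ under $p_U$, we get
\begin{equation*}
\int_{\bD}(1-|\zeta|^2)^2\,\overline{\phi(\zeta)}\,\zeta^j\,\mathrm dA(\zeta)=0\qquad\text{for all }j\geq0.
\end{equation*}
So all Taylor coefficients of $\phi$ vanish, as claimed.

It follows that $I(M)$ consists of holomorphic fields, and $\dim I(M)\leq6$. By Proposition~\ref{prop:count}, $\dim M$ is bounded independently of $M$. Thus $\mathcal B_2(G_U)$ is finite-dimensional, and Theorem~\ref{thm:classical} applies.
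\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:area}]
Let $U_1,\,\dots,\,U_n$ be pairwise inequivalent components of $\Omega_B$, and write $G_j\coloneqq G_{U_j}$. Fix $k\geq1$, and let $M$ be the space of forms $\sum_j\mu_{\phi_j}$ with $\phi_j\in\mathcal B_{k+1}(G_j)$. We claim that $I(M)=\{0\}$.

Let $v\in I(M)$ be a potential of $\sum_j\mu_{\phi_j}$, and let $v_j$ be its lift to the universal cover of $U_j$. The product $v_j\phi_j$ is a smooth $G_j^+$-invariant differential of type $\mathrm d\zeta$. Up to a constant factor, its exterior derivative is the square of the hyperbolic norm of $\phi_j$ times the hyperbolic area form.

By Proposition~\ref{prop:lattice}, $\bD/G_j^+$ is compact apart from finitely many cusps. At a cusp, use a coordinate $\zeta=x+iy\in\bH$ in which the stabilizer is generated by $\zeta\mapsto\zeta+1$. The function $\phi_j$ is periodic and $O(y^{-k-1})$, so it is $O(e^{-2\pi y})$. By Proposition~\ref{prop:decay} and \eqref{eq:metric}, the hyperbolic norm $\rho^k|v|$ is at most $C\ell^k$. Together with \eqref{eq:cusp}, this gives
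\begin{equation*}
|v_j(x+iy)|\leq Cy^{2k}\qquad\text{for }0\leq x\leq1\text{ and }y\geq1.
\end{equation*}
The integral of $v_j\phi_j$ over the closed horocycle at height $y$ therefore tends to $0$ as $y\to+\infty$. Stokes' theorem now shows that $\phi_j=0$.

Thus $v$ is holomorphic on $\RS$. By Proposition~\ref{prop:decay}, it vanishes to order at least $k$ at each point of $\partial\Omega_B$, and there are at least three such points. A nonzero holomorphic $k$-field has only $2k$ zeros, so $v=0$. This proves the claim.

Proposition~\ref{prop:count} and Theorem~\ref{thm:classical} now yield
\begin{equation*}
\frac{k+1}\pi\sum_{j=1}^n\area(\bD/G_j)\leq2k\bigl(|B|+2r-2\bigr)+O(1),
\end{equation*}
where the error term does not depend on $k$. We divide by $k$ and let $k\to+\infty$. As the components were arbitrary, \eqref{eq:area} follows from \eqref{eq:quotient}.

Every lattice has coarea at least $\pi/42$, which gives the bound on the number of components. Finally, if a component $U$ is wandering, then the deck group of $p_U$ has finite index in $G_U$. So $U$ has finite hyperbolic area, and its complement in $\RS$ is finite.
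\end{proof}

\section{Convergence of Poincar\'e series on the limit set}\label{sec:series}

In this section, we prove Theorem~\ref{thm:series}. To each non-elliptic orbit with a convergent series we attach an invariant form made of point masses. We then study the invariant potentials of these forms on $\Omega$, on $\Lambda\smallsetminus\cI$, and on $\cI$ in turn.

Fix $s>0$ and an integer $k\geq3$ with $k+1\geq3s$. Let $z\in\mathcal D_s$ be non-elliptic, and consider $k$-forms whose coefficient is a point mass $a$ at $z$. Pushing forward by a holomorphic branch $f$ multiplies $a$ by $f'(z)^{k+1}$, and an antiholomorphic branch acts in the same way after conjugating $a$. The holomorphic branches fixing $z$ have multiplier $1$, so they act trivially. The antiholomorphic ones, if there are any, all act by the same reflection of the $a$-plane.

We may therefore choose $a\neq0$ fixed by all branches that fix $z$, and spread it along $\cO(z)$. The result is an invariant $k$-form with a point mass $a_w$ at each $w\in\cO(z)$. Its spherical norm at $w=f(z)$ is $|a_w|=|a|\,|Df(z)|^{k+1}$, so
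\begin{equation}\label{eq:third}
\sum_{w\in\cO(z)}|a_w|^{1/3}<+\infty.
\end{equation}

Choose one such form for each non-elliptic orbit in $\mathcal D_s$. These forms are linearly independent, and we denote their span by $\mathcal A$. Let $\cV$ be the space of invariant potentials of forms in $\mathcal A$. By Proposition~\ref{prop:codim}, $\dbar\cV$ has finite codimension in $\mathcal A$. We identify fields that agree almost everywhere with respect to area.

\begin{lemma}\label{le:regularpart}
The restrictions to $\Omega$ of the fields in $\cV$ form a finite-dimensional space.
\end{lemma}

\begin{proof}
Assume that $\Omega\neq\emptyset$, and choose $B\supseteq\CV$ with at least three points. A field $v\in\cV$ is holomorphic on $\Omega_B$ and satisfies $|v|\leq C/\tau$ there. By \eqref{eq:metric}, its hyperbolic norm is at most $Ce^{(k+1)\ell}$.

By Theorem~\ref{thm:area}, the restriction of $v$ to $\Omega_B$ is determined by its lifts from finitely many components $U$, and each lift is invariant under the lattice $G_U^+$. At a cusp of this lattice, \eqref{eq:cusp} shows that the lift is $O(e^{Ay})$, where $A$ does not depend on $v$. The lift therefore defines a meromorphic $k$-field on the compactification of $\bD/G_U^+$, with poles of bounded order on a fixed finite set. Such fields form a finite-dimensional space.
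\end{proof}

The fields in $\cV$ need not be continuous on $\Lambda$. In the next lemma, we pass from $v$ to a form of lower weight, whose potential is continuous.

\begin{lemma}\label{le:limitpart}
The restrictions to $\Lambda\smallsetminus\cI$ of the fields in $\cV$ form a finite-dimensional space.
\end{lemma}

\begin{proof}
Fix $p$ with $2<p<2k/(k-2)$. Let $\mathcal N$ be the space of invariant $(k-1)$-forms in $L^p$ that vanish outside $\Lambda\smallsetminus\cI$. We first show that $\mathcal N$ is finite-dimensional.

Let $B'$ be the finite set of images, under both projections, of all ramification points of either projection. The potentials $u$ of forms in $\mathcal N$ are continuous. By Proposition~\ref{prop:codim}, those that are invariant and vanish on $B'$ form a subspace of finite codimension. Such a field $u$ vanishes on $\cO(\CV)$, because each step in a grand orbit is either given by a branch or has both ends in $B'$. Hence $\{u\neq0\}$ is isometric for the metric $|u(z)|^{-1/(k-1)}|\mathrm dz|$, and so it lies in $\Omega\cup\cI$. The gradient of a Sobolev function vanishes almost everywhere on its zero set. Thus $\dbar u=0$ almost everywhere on $\Lambda\smallsetminus\cI$, and hence on $\RS$. It follows that $\dim\mathcal N<+\infty$.

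For $v\in\cV$, the expression
\begin{equation*}
\mu_v\coloneqq v(z)\,|v(z)|^{-2/k}\,\mathrm d\overline z\,\mathrm dz^{-(k-1)},
\end{equation*}
taken to be $0$ where $v=0$, defines an invariant $(k-1)$-form. It belongs to $L^p$ because $p(1-2/k)<2$.

Call a measurable invariant set $E\subseteq\Lambda\smallsetminus\cI$ of positive area \emph{charged} if some $v\in\cV$ is nonzero almost everywhere on $E$. In that case, the restriction of $\mu_v$ to $E$ is a nonzero element of $\mathcal N$. So a family of pairwise disjoint charged sets has at most $\dim\mathcal N$ members. Choose such a family $E_1,\,\dots,\,E_n$ with $n$ maximal. Then every $v\in\cV$ vanishes almost everywhere on the rest of $\Lambda\smallsetminus\cI$. Moreover, every measurable real function on $E_j$ that is constant on grand orbits is constant almost everywhere.

Let $v_0\in\cV$ be nonzero almost everywhere on $E_j$, and let $v_1,v_2,v_3\in\cV$. The Gram matrix of the three vectors $v_i/v_0\in\bC=\mathbb R^2$ is invariant, hence constant on $E_j$, and it is singular. A nontrivial real combination of $v_1,v_2,v_3$ therefore vanishes on $E_j$. The space in the statement thus has dimension at most $2n$.
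\end{proof}

\begin{lemma}\label{le:indiscretepart}
The fields in $\cV$ are holomorphic on $\cI$. On each indiscrete domain, any two of them are linearly dependent over $\bC$.
\end{lemma}

\begin{proof}
Let $z\in\cI$, and let $f_n\to\id$ be the branches given by Lemma~\ref{le:isometric}. Suppose that $z$ is a non-elliptic point of $\mathcal D_s$. Since $|Df_n(z)|\to1$ and $P_s(z)<+\infty$, the points $f_n(z)$ form a finite set. Hence, for large $n$, we have $f_n(z)=z$ and so $f_n'(z)=1$. Being a local isometry, $f_n$ maps a small ball of the invariant metric around $z$ into itself. The Schwarz lemma then gives $f_n=\id$, a contradiction. So the forms in $\mathcal A$ vanish on the open set $\cI$, which proves the first assertion.

Let $h$ be the quotient of two fields in $\cV$ that do not vanish identically near $z$. Then $h$ is meromorphic and $h\circ f_n=h$. If $h$ were not constant, it would be injective near some point of the disk on which $f_n\to\id$. This would again force $f_n=\id$ for large $n$.
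\end{proof}

These three lemmas suffice when there are finitely many indiscrete domains up to equivalence. In general, we must also show that the constant of proportionality cannot change from one domain to another. This is where we use \eqref{eq:third}. As in Borel's theory of monogenic functions, the proof removes a small disk around each pole.

\begin{lemma}\label{le:ratio}
Let $v_1,v_2\in\cV$ vanish almost everywhere outside $\cI$, and suppose that $\dbar v_1$ and $\dbar v_2$ have no atom in common. Suppose further that $v_1=cv_2\not\equiv0$ on some indiscrete domain, where $c\in\bC\smallsetminus\{0\}$. Then $v_1=cv_2$ almost everywhere on $\RS$.
\end{lemma}

\begin{proof}
Let $\beta$ be a smooth function with compact support in $\bC\smallsetminus\{0\}$ and $\beta(c)=1$. Put $\Phi(\xi_1,\xi_2)\coloneqq\xi_1\beta(\xi_1/\xi_2)$, with $\Phi=0$ when $\xi_2=0$. This function is homogeneous of degree one and smooth away from the origin, hence Lipschitz on $\bC^2$. So $w\coloneqq\Phi(v_1,v_2)$ is a $k$-field, and
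\begin{equation}\label{eq:min}
|w|\leq C\min\{|v_1|,\,|v_2|\}.
\end{equation}
By Lemma~\ref{le:indiscretepart}, the sphere is covered, up to a null set, by countably many sets on each of which $w$ is a constant multiple of $v_1$. We claim that $w$ is holomorphic.

On a coordinate disk $\Delta$, we can write
\begin{equation*}
(v_1,v_2)(z)=h(z)+\sum_n\frac{a_n}{z-z_n}.
\end{equation*}
Here $h$ is holomorphic near $\overline\Delta$, the points $z_n$ are distinct, and each $a_n\in\bC^2$ has exactly one nonzero coordinate. By \eqref{eq:third}, the numbers $\lambda_n\coloneqq|a_n|^{1/3}$ are summable. For $0<\epsilon<1$, let
\begin{equation*}
K_\epsilon\coloneqq\{z\in\Delta:|z-z_n|\geq\epsilon\lambda_n\text{ for all }n\}.
\end{equation*}

On $K_\epsilon$, the $n$th term of the series is bounded by $\lambda_n^2/\epsilon$, and its difference quotients are bounded by $\lambda_n/\epsilon^2$. Hence $v_1$ and $v_2$ are Lipschitz on $K_\epsilon$ and, by dominated convergence, complex differentiable relative to $K_\epsilon$. Let $w_\epsilon$ be a Lipschitz extension of $w|_{K_\epsilon}$ to $\Delta$. Lipschitz functions that agree on a set have the same gradient almost everywhere on it. Applying this to each of the countably many sets above, we obtain $\dbar w_\epsilon=0$ almost everywhere on $K_\epsilon$.

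Let $A_n\coloneqq\{\epsilon\lambda_n<|z-z_n|<2\epsilon\lambda_n\}$ and
\begin{equation*}
\chi_\epsilon(z)\coloneqq\inf_n\min\Bigl\{1,\,\max\Bigl\{0,\,\frac{|z-z_n|}{\epsilon\lambda_n}-1\Bigr\}\Bigr\}.
\end{equation*}
This function vanishes outside $K_\epsilon$ and tends to $1$ in measure as $\epsilon\to0$. It belongs to $W^{1,1}(\Delta)$, with gradient bounded by the integrable function $\sum_n(\epsilon\lambda_n)^{-1}\mathbf 1_{A_n}$. Since $\chi_\epsilon w=\chi_\epsilon w_\epsilon$, the product rule gives
\begin{equation}\label{eq:cutoff}
\int_\Delta\bigl|\dbar(\chi_\epsilon w)\bigr|\,\mathrm dA\leq3\pi\sum_n\lambda_n\cdot\epsilon\sup_{A_n\cap K_\epsilon}|w|.
\end{equation}

We have $\epsilon|w|\leq C$ on $K_\epsilon$, uniformly in $\epsilon$. Now fix $n$, and let $v_i$ be the field that has no pole at $z_n$. For each $N$, the first $N$ terms of its series stay bounded on $A_n$ as $\epsilon\to0$. The remaining terms contribute at most $\epsilon^{-1}\sum_{m>N}\lambda_m^2$ on $K_\epsilon$. Thus $\epsilon\sup_{A_n\cap K_\epsilon}|v_i|\to0$, and by \eqref{eq:min} the same holds for $w$. By dominated convergence, the right-hand side of \eqref{eq:cutoff} tends to $0$. Since $\chi_\epsilon w\to w$ in $L^1(\Delta)$, we conclude that $\dbar w=0$, which proves the claim.

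The field $w$ is not identically zero, so it is nonzero almost everywhere. Hence $v_1/v_2$ lies in the support of $\beta$ almost everywhere. Letting this support shrink to $c$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:series}]
Let $\cV_0\subseteq\cV$ be the subspace of fields that vanish almost everywhere outside $\cI$. By Lemmas~\ref{le:regularpart} and~\ref{le:limitpart}, $\dbar\cV_0$ has finite codimension $N$ in $\mathcal A$.

Suppose that $\mathcal D_s$ is uncountable. Grand orbits are countable, and so is the set of elliptic points. We can therefore find uncountably many disjoint collections, each consisting of $N+1$ non-elliptic orbits in $\mathcal D_s$. Each collection carries a nonzero form in $\dbar\cV_0$, and the corresponding field in $\cV_0$ is not identically zero on some indiscrete domain. There are only countably many such domains, so two of these fields, $v_1$ and $v_2$, are nonzero on the same one. By Lemmas~\ref{le:indiscretepart} and~\ref{le:ratio}, $\dbar v_1=c\,\dbar v_2$ for some $c\neq0$. This is impossible, as the two forms have no atom in common. Hence $\mathcal D_s$ is countable.

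Suppose next that there are finitely many indiscrete domains up to equivalence. A field in $\cV_0$ that vanishes on an indiscrete domain vanishes on all equivalent ones. By Lemma~\ref{le:indiscretepart}, $\cV_0$ is finite-dimensional, and hence so is $\mathcal A$. Thus $\mathcal D_s$ contains finitely many non-elliptic orbits.

It remains to treat a $\delta$-conformal measure $\nu$. If $z\notin\cO(\CV)$ is an atom, then \eqref{eq:conf} gives $\nu(\{z\})P_\delta(z)=\nu(\cO(z))<+\infty$, so $z\in\mathcal D_\delta$. As $\cO(\CV)$ consists of finitely many orbits, this completes the proof of (\ref{it:D2}).

Finally, let $\nu$ be non-atomic, and let $E\subseteq\Lambda$ be a Borel set that meets each grand orbit at most once. After removing a countable set, we may assume that $E$ avoids $\cO(\CV)$ and that the identity is the only holomorphic germ of a branch fixing a point of $E$. For $z\in E$, the value $|Df(z)|$ then depends only on $f(z)$.

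Let $f_1,f_2,\,\dots$ be injective branches that represent all germs. Let $E_j$ be the set of points $z\in E$ at which $f_j(z)$ is defined and differs from every $f_i(z)$ with $i<j$. The sets $f_j(E_j)$ are pairwise disjoint, so
\begin{equation*}
\int_EP_\delta\,\mathrm d\nu=\sum_j\int_{E_j}|Df_j|^\delta\,\mathrm d\nu=\sum_j\nu(f_j(E_j))<+\infty.
\end{equation*}
Thus $\nu$-almost every point of $E$ lies in the countable set $\mathcal D_\delta$. It follows that $\nu(E)=0$, which completes the proof of (\ref{it:D1}).
\end{proof}

\begin{thebibliography}{BLLM24}

\bibitem[Ahl64]{Ah} L.~V.~Ahlfors, \emph{Finitely generated Kleinian groups}, Amer. J. Math. \textbf{86} (1964), 413--429.

\bibitem[AL08]{AL} A.~Avila and M.~Lyubich, \emph{Hausdorff dimension and conformal measures of Feigenbaum Julia sets}, J. Amer. Math. Soc. \textbf{21} (2008), 305--363.

\bibitem[Ber67]{Be} L.~Bers, \emph{Inequalities for finitely generated Kleinian groups}, J. Analyse Math. \textbf{18} (1967), 23--41.

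\bibitem[BL20]{BL} S.~Bullett and L.~Lomonaco, \emph{Mating quadratic maps with the modular group II}, Invent. Math. \textbf{220} (2020), 185--210.

\bibitem[BLLM24]{BLLM} S.~Bullett, L.~Lomonaco, M.~Lyubich, and S.~Mukherjee, \emph{Mating parabolic rational maps with Hecke groups}, arXiv:2407.14780.

\bibitem[BLR26]{BLR} S.~Bullett, L.~Lomonaco, and M.~Ratis Laude, \emph{Matings between compositions of rational maps and free products of finite cyclic groups}, arXiv:2607.14364.

\bibitem[BP94]{BP94} S.~Bullett and C.~Penrose, \emph{Mating quadratic maps with the modular group}, Invent. Math. \textbf{115} (1994), 483--511.

\bibitem[BP01]{BP01} S.~Bullett and C.~Penrose, \emph{Regular and limit sets for holomorphic correspondences}, Fund. Math. \textbf{167} (2001), 111--171.

\bibitem[Fat29]{Fa} P.~Fatou, \emph{Notice sur les travaux scientifiques de M. P. Fatou}, Paris, 1929.

\bibitem[Gre67]{Gr} L.~Greenberg, \emph{On a theorem of Ahlfors and conjugate subgroups of Kleinian groups}, Amer. J. Math. \textbf{89} (1967), 56--68.

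\bibitem[HLL24]{HLL} N.~Hemmingsson, X.~Li, and Z.~Li, \emph{Conformal measures of (anti)holomorphic correspondences}, arXiv:2409.01361.

\bibitem[Kra72]{Kr} I.~Kra, \emph{Automorphic forms and Kleinian groups}, W.~A.~Benjamin, Reading, MA, 1972.

\bibitem[Lev02]{Le} G.~Levin, \emph{On an analytic approach to the Fatou conjecture}, Fund. Math. \textbf{171} (2002), 177--196.

\bibitem[Lim26]{Li} W.~R.~Lim, \emph{Wandering continua, renormalization, and Lebesgue measure on Julia sets}, arXiv:2611.05949.

\bibitem[LLM24]{LLM} Y.~Luo, M.~Lyubich, and S.~Mukherjee, \emph{A general dynamical theory of Schwarz reflections, B-involutions, and algebraic correspondences}, arXiv:2408.00204.

\bibitem[LM25]{LM} L.~Lomonaco and S.~Mukherjee, \emph{Algebraic correspondences and Schwarz reflections: Where rational dynamics meets Kleinian groups}, arXiv:2511.08408.

\bibitem[LMM23]{LMM} M.~Lyubich, J.~Mazor, and S.~Mukherjee, \emph{Antiholomorphic correspondences and mating I: realization theorems}, arXiv:2303.02459.

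\bibitem[LMM26]{LMjM} Y.~Luo, M.~Mj, and S.~Mukherjee, \emph{Mateability of Fuchsian lattices with polynomials, and failure of algebraicity}, arXiv:2611.25006.

\bibitem[Mak05]{Ma} P.~Makienko, \emph{Remarks on the Ruelle operator and the invariant line fields problem: II}, Ergodic Theory Dynam. Systems \textbf{25} (2005), 1561--1581.

\bibitem[Mil06]{Mi} J.~Milnor, \emph{Dynamics in one complex variable}, third ed., Ann. of Math. Stud., vol.~160, Princeton University Press, 2006.

\bibitem[MS98]{MS} C.~T.~McMullen and D.~P.~Sullivan, \emph{Quasiconformal homeomorphisms and dynamics III. The Teichm\"uller space of a holomorphic dynamical system}, Adv. Math. \textbf{135} (1998), 351--395.

\bibitem[Sul81a]{Su81a} D.~Sullivan, \emph{A finiteness theorem for cusps}, Acta Math. \textbf{147} (1981), 289--299.

\bibitem[Sul81b]{Su81b} D.~Sullivan, \emph{On the ergodic theory at infinity of an arbitrary discrete group of hyperbolic motions}, Riemann surfaces and related topics, Ann. of Math. Stud., vol.~97, Princeton University Press, 1981, pp.~465--496.

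\bibitem[Sul85]{Su85} D.~Sullivan, \emph{Quasiconformal homeomorphisms and dynamics I. Solution of the Fatou--Julia problem on wandering domains}, Ann. of Math. (2) \textbf{122} (1985), 401--418.

\bibitem[Ye26]{Ye} Z.~Ye, \emph{Hyperbolic area of Fatou components and new proofs of no-wandering-domain theorems}, arXiv:2609.23834.

\end{thebibliography}

\end{document}
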